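\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof}: }{\hspace*{\fill}$\Box$\medskip}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\begin{center}
{\Large\bf Point-interacting Brownian motions converge\\[2pt] to the directed landscape}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.} We consider ordered Brownian particles which share the local time of each collision in the ratio $p:q$. For every $0<p<q$ we prove that the dynamics converges to the directed landscape, locally uniformly in space and time, and that all initial data of subparabolic growth converge to the KPZ fixed point. This confirms the formal asymptotics of Sasamoto and Spohn and, for point interactions, their conjectures on wedge, flat, and stationary initial conditions. Finite-dimensional convergence persists for a vanishing asymmetry $q-p\gg t^{-1/4}(\log t)^{3/4}$, and this threshold is sharp. The proof places the system between two tandems of queues and recovers its transition probability from one-point distributions.

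\section{Asymmetric collisions and KPZ universality}\label{sec1}

Start Brownian particles at the origin and let each one be reflected at its left neighbor. The $n$-th particle is then distributed as the top eigenvalue of an $n\times n$ GUE matrix \cite{Bar,GTW}, so that for large $n$
\begin{equation}
X_n(t)\simeq 2\sqrt{nt}+t^{1/2}n^{-1/6}\xi_{\rm GUE}\,.
\end{equation}
Much more is known about this totally asymmetric system. The classical initial conditions are treated in \cite{WFS}. General ones lead to the KPZ fixed point \cite{MQR,NQR}, and the dynamics as a whole converges to the directed landscape \cite{DOV}. These results rely on a last passage representation and on determinantal formulas.

Neither is available once the reflection acts on both partners, with weight $q$ on the right particle and $p=1-q$ on the left one. Sasamoto and Spohn \cite{SS} showed that this system is self-dual. Their main theorem is a Fredholm determinant for the number $N(u,t)$ of particles to the left of $u$, for half-Poisson initial data. With $\gamma=q-p>0$, a formal saddle point expansion led them to
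\begin{equation}\label{SSlimit}
\lim_{t\to\infty}\P\big(N(at,t/\gamma)\ge \tfrac14a^2t-(a/2)^{2/3}t^{1/3}r\big)=F_{\rm GUE}(r)\,,\qquad 0<a<2\,.
\end{equation}
They also conjectured GUE, GOE, and Baik-Rains fluctuations for wedge, flat, and stationary data.

Since then, Banerjee, Budhiraja, and Rudzis \cite{BBR} have constructed the two-sided system and obtained the KPZ equation, in equilibrium and for $\gamma$ of order $t^{-1/4}$. The model is the low density limit of the asymmetric simple exclusion process (ASEP). For step initial data, the one-point law in this limit was related to the discrete Hermite ensemble by Borodin and Olshanski \cite{BO}. For the ASEP itself, Aggarwal, Corwin, and Hegde \cite{ACH1,ACH2} proved convergence to the directed landscape and the KPZ fixed point. Their theorems keep density and asymmetry fixed and do not cover the Brownian system. To our knowledge, convergence to the KPZ fixed point has not been established for any $0<p<q$.

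We prove it for all such $p$, together with convergence to the directed landscape, see Theorem \ref{main}. The asymmetry may depend on $t$, provided $\gamma^4t\gg(\log t)^3$. When $\gamma^4t$ is of order $(\log t)^3$ the statement fails by a shift, which we compute.

The strategy is that of Vir\'ag \cite{V}. He showed that a rich enough family of spiked one-point laws determines the KPZ fixed point, and applied this to polymers. His argument uses the linear dependence of a partition function on its initial data, for which our model has no counterpart. We proceed as follows. The initial configuration is produced by a tandem of queues, and the configuration at time $t$ is fed into a second tandem. Both are $q$-TASEPs, with space playing the role of time. If their boundary data come from the geometric steps of \cite{BC2}, the output has a Fredholm determinant whose limit does not depend on $p/q$. By a Laplace inversion the same then holds for arbitrary boundary data, and these can imitate any initial profile and any test function. Monotonicity and an approximate time reversal symmetry take the place of linearity. The passage from the fixed point to the landscape uses a theorem of Dauvergne and Zhang \cite{DZ}. As in \cite{ACH2,DZ}, we repeatedly use that two ordered random variables with the same law coincide.

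Our method is tied to point interactions. The conjectures of \cite{SS} are formulated also for smooth potentials, and we make no claim about that case.

\section{Dynamics with point interactions, main result}\label{sec2}

Let $0<p<q$, $p+q=1$, and set $\tau=p/q$, $\gamma=q-p$, $\beta=-\log\tau$. Thus $\gamma=(1-\tau)/(1+\tau)$. Let $\{B_j,j\in\Z\}$ be independent standard Brownian motions. The system with labels $m\le j\le n$ is the pathwise unique ordered solution \cite{HR,KPS} of
\begin{equation}\label{sde}
X_j(t)=X_j(0)+B_j(t)-p\Lambda_j(t)+q\Lambda_{j-1}(t)\,.
\end{equation}
Here $\Lambda_{m-1}=\Lambda_n=0$, and $\Lambda_j$ is continuous, starts from $0$, and increases only when $X_j=X_{j+1}$. For $p=0$ the solution is $X^0_n(t)=\max_{j\le n}\big(X_j(0)+D^0(j,0;n,t)\big)$, where $D^0$ is the Brownian last passage time through $B_j,\dots,B_n$. Comparison results such as the following are standard \cite{Sar}.

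\begin{lemma}\label{comp}
(i) Let $X,X'$ have labels $[m,n]$, $[m',n']$ with $m'\le m\le n'\le n$. If $X_j\le X_j'$ for $m\le j\le n'$ initially, then this holds at all times.\\
(ii) With $\omega_i(t)=\sup_{s\le t}(B_i(s)-B_{i+1}(s))$ one has $\Lambda_j-\Lambda_{j-1}\le2\sum_{i\ge j}\tau^{i-j}\omega_i$.\\
(iii) For equal initial data, $0\le X^0_j(t)-X_j(t)\le p\sum_{i\le j}\Lambda_i(t)$.
\end{lemma}
\begin{proof}
(i) Let $d_j=(X_j-X'_j)^+$. Since $q\tau=p$, the differential of $\sum_{j=m}^{n'}\tau^jd_j^2$ is
\[
2p\sum_{j=m}^{n'-1}\tau^j(d_{j+1}-d_j)(\dd\Lambda_j-\dd\Lambda_j')
\]
plus nonpositive boundary terms. One has $d_{j+1}\le d_j$ on the support of $\dd\Lambda_j$, and $d_{j+1}\ge d_j$ on the support of $\dd\Lambda'_j$. Hence the sum remains zero.

(ii) Skorokhod's formula for the $j$-th gap gives $\Lambda_j\le\omega_j+p\Lambda_{j+1}+q\Lambda_{j-1}$, that is, $q(\Lambda_j-\Lambda_{j-1})\le\omega_j+p(\Lambda_{j+1}-\Lambda_j)$. Iterate and use $\Lambda_n-\Lambda_{n-1}\le0$.

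(iii) $X$ is the solution for $p=0$ driven by the paths $B_j-p\Lambda_j$.
\end{proof}

A \emph{configuration} is a nondecreasing sequence $(X_j)_{j\in\Z}$ in $[-\infty,\infty)$, particles at $-\infty$ being absent. We define $X(t)$ by keeping the labels $[m,n]$ and letting first $n\to\infty$, then $m\to-\infty$. By (i) both limits are monotone, and by (ii) the first is finite. The second is finite if $\limsup_{j\to-\infty}X_j/|j|<0$, because $\sum_{j=m}^n\tau^je^{\lambda X_j(t)-\lambda^2t/2}$ is a positive local martingale for every $\lambda$. The evolution preserves order and commutes with translations. In law it is invariant under shifts of the labels and under Brownian scaling.

Let $D(m,s;n,t)$ be the position of particle $n$ at time $t$, if the particles $j\ge m$ start at the origin at time $s$ and the others are absent. We call such data \emph{packed}. By Lemma \ref{comp}(i),
\begin{equation}\label{restart}
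X_n(t)\ge X_m(s)+D(m,s;n,t)\,.
\end{equation}

By Brownian scaling it suffices to consider unit density. For $\ep>0$ and $(x,s)\in\R^2$ we set $n(x,s)=\lfloor\ep^{-3}s+2\ep^{-2}x\rfloor$ and $\hat s=\ep^{-3}s/\gamma$, and define
\begin{align}
h_\ep(y,t)&=\ep\big(X_{n(y,t)}(\hat t\,)-n(y,t)-\ep^{-3}t\big)\,,\\
\cL_\ep(x,s;y,t)&=\ep\big(D(n(x,s),\hat s;n(y,t),\hat t\,)-n(y,t)+n(x,s)-\ep^{-3}(t-s)\big)\,.
\end{align}
A function $f:\R\to[-\infty,\infty)$ determines the initial configuration
\[
X[f]_j=\sup\{n(x,0)+\ep^{-1}f(x)\,:\,n(x,0)\le j\}\,,
\]
and every configuration arises in this way. We write $f_\ep\to f$ if
\begin{equation}\label{usc}
\limsup_{\ep\to0} f_\ep(x_\ep)\le f(x)\quad\text{whenever }x_\ep\to x\,,
\end{equation}
and if for each $x$ there is some $x_\ep\to x$ with $f_\ep(x_\ep)\to f(x)$. We put $\varpi_\ep(x)=\min(x^2,|x|/\ep)$. The sequence $f_\ep$ is \emph{admissible} if $f_\ep\to f\not\equiv-\infty$ and
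\begin{equation}\label{growth}
\limsup_{\ep\to0}\,\sup_x\big(f_\ep(x)-\alpha\varpi_\ep(x)\big)<\infty\quad\text{for every }\alpha>0\,.
\end{equation}

Let $\cL$ be the directed landscape of \cite{DOV}. The KPZ fixed point started from $f$ is
\[
\fh(y,t)=\sup_x\big(f(x)+\cL(x,0;y,t)\big)\,.
\]
For $f$ as above it is finite and continuous on $t>0$, by \cite[Corollary 10.7]{DOV}. For $p=0$, \cite[Theorem 1.5]{DOV} states that the rescaled last passage times $\cL^0_\ep$ converge in law to $\cL$, locally uniformly. (The coordinates there are ours composed with $(x,s)\mapsto(-x,s+2\ep x)$, and $\cL$ is reflection invariant.)

We allow $\tau$ to depend on $\ep$, subject to
\begin{equation}\label{H}
\ep\log(1/\ep)\ll\beta\ll\ep^{-1}\qquad\text{as }\ep\to0\,.
\end{equation}
Every fixed $0<\tau<1$ qualifies.

\begin{theorem}\label{main}
Assume (\ref{H}).\\
(i) The finite-dimensional distributions of $\cL_\ep$ converge to those of $\cL$.\\
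(ii) Let $X(0)=X[f_\ep]$ with $f_\ep$ admissible. Then the finite-dimensional distributions of $h_\ep$ converge to those of $\fh$. This holds jointly with (i), and jointly for any finite number of initial data driven by the same Brownian motions.\\
(iii) If in addition $\beta\gg\ep\log^2(1/\ep)$, in particular if $\tau$ is fixed, then (i) and (ii) hold for the topology of locally uniform convergence on $\{s<t\}$ and on $\{t>0\}$.

The lower bound in (\ref{H}) cannot be relaxed. If $\beta^{-1}\ep\log(1/\ep)\to c\in(0,\infty)$, then $\cL_\ep(0,0;0,1)$ converges in law to $\xi_{\rm GUE}-c$.
\end{theorem}

We do not know whether the extra logarithm in (iii) is needed. The limit (\ref{SSlimit}) and the other classical cases are deduced in Appendix \ref{appB}.

Throughout, $T=\ep^{-3}$ and
\begin{equation}
\ell=\lceil30\beta^{-1}\log(1/\ep)\rceil\,,\qquad\chi=\sum_{i\ge1}\frac{\tau^i}{1-\tau^i}\le\beta^{-1}\Big(1+\log\frac1{1-\tau}\Big)\,.
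\end{equation}
Under (\ref{H}) one has $\tau^\ell\le\ep^{30}$ and $(1-\tau)/\ep\to\infty$, while $\ep\ell\to0$ and $\ep\chi\to0$. Positive constants $c,C$ may change from line to line.

\section{Duality, approximate time reversal}\label{sec3}

Let $Z(t)$ denote the mirror dynamics, in which $p$ and $q$ are interchanged, and let $P_t$ be its semigroup. We use two results of \cite{SS} on finite systems. The first is the duality \cite[Theorem 2.1]{SS},
\begin{equation}\label{dual}
\E H(X(t),Z)=\E H(X,Z(t))\,,\qquad H(X,Z)=\prod_j\tau^{\#\{i\,:\,X_i<Z_j\}}\,.
\end{equation}
The second is contained in \cite[Theorem 6.1, Lemmas 6.2 and 6.3]{SS}. For $t>0$ the law of $Z(t)$ has a density. If $\phi$ is smooth with compact support in the open Weyl chamber, then $P_t\phi$ is smooth up to the boundary, solves the heat equation, and satisfies
\begin{equation}\label{bc}
(q\partial_j-p\partial_{j+1})P_t\phi=0\quad\text{on }\{Z_j=Z_{j+1}\}\,.
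\end{equation}

We need a duality function which approximates the indicator of $\{X_j<Z_j\text{ for all }j\}$. For the ASEP, duality functions of the following product form appear in \cite{BC3,GW}.

\begin{lemma}\label{Wdual}
Let $X,Z$ have labels $[m,n]$, $[m',n']$, let $N(u)=m-1+\#\{i:X_i<u\}$, and set
\[
W(X,Z)=\prod_{j=m'}^{n'}\big(1-\tau^{N(Z_j)-j+1}\big)\,.
\]
Then $\E W(X(t),Z)=\E W(X,Z(t))$.
\end{lemma}
\begin{proof}
For a function $\phi$ of $k$ ordered variables put $I_k\phi(Z)=\sum_{|S|=k}\tau^{-\sum_{j\in S}j}\phi(Z_S)$, where $S\subset[m',n']$. The map $I_k$ preserves the boundary condition (\ref{bc}). Indeed, a set $S$ containing both $j$ and $j+1$ contributes zero. The sets containing exactly one of them cancel in pairs, since $q\tau^{-j}=p\tau^{-j-1}$.

For smooth $\phi$ as above, It\^o's formula now shows that $I_kP_{t-s}\phi(Z(s))$ is a bounded martingale. Hence $P_tI_k\phi=I_kP_t\phi$. By absolute continuity this extends to bounded measurable $\phi$. Finally $W(X,\cdot)=\sum_k(-\tau^m)^kI_kH(X,\cdot)$, and (\ref{dual}) applies to each term.
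\end{proof}

\begin{pro}\label{rev}
Assume (\ref{H}) and set $\ell_j=\ell+\lfloor\ep^4|j|\rfloor$. Let $X,X'$ be configurations, the second of which has a first particle. Then
\[
\P\big(X_j(t)+X'_{-j}\le0\ \text{for all }j\big)\ge\P\big(X_{j+\ell_j}+X'_{-j}(t)<0\ \text{for all }j\big)-C\ep^{25}\,.
\]
\end{pro}
\begin{proof}
The sequence $Z_j=-X'_{-j}$ follows the mirror dynamics and has a last label $n'$. Restrict $X$ to $[m,n]$ and $Z$ to $[m',n']$, where $m'\le m\le n'$ and $n\ge n'+\ell_{n'}$. (If $X$ has no particle with label $\le n'$, there is nothing to prove.)

The exponents $N(Z_j)-j+1$ are nonnegative at $j=m'$ and drop by at most one in each step. Hence $0\le W\le1$, and $W=0$ unless $X_j<Z_j$ for all $m\le j\le n'$. Conversely, suppose that $X_{j+\ell_j}<Z_j$ for all $j\le n'$ with $j+\ell_j\ge m$. Then every exponent exceeds $\ell_j$, and $W\ge1-\sum_j\tau^{\ell_j}\ge1-C\ep^{25}$.

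Insert these bounds in Lemma \ref{Wdual} and let $n\to\infty$, $m'\to-\infty$. On the left, $X(t)$ only decreases. On the right, the event consists of finitely many strict inequalities, and $Z(t)$ increases to its limit. Finally let $m$ decrease to the first label of $X$, or to $-\infty$.
\end{proof}

\section{Tandem queues, contour integrations}\label{sec4}

A \emph{tandem} of $k$ queues with rate $\rho$ is an array $N^0(u)\ge N^1(u)\ge\dots\ge N^k(u)$ of nondecreasing integer valued functions. The input $N^0$ is given. As $u$ increases, $N^i$ jumps by one at rate $\rho(1-\tau^{N^{i-1}-N^i})$. To construct it, give each queue a Poisson clock of rate $\rho$, and give each ring an independent mark $\mathsf m$ with $\P(\mathsf m\ge j)=\tau^j$. At a ring, $N^i$ jumps if $N^{i-1}-N^i>\mathsf m$. The array is increasing in its input and its initial values, and decreasing in the marks. With all marks equal to zero it consists of ordinary exponential queues.

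We use two independent tandems.
\begin{itemize}
\item The \emph{source} has $N^0=\infty$ and starts at $u=0$ from integers $a_1\ge\dots\ge a_k$. It defines $X_j(0)=\inf\{u:N^k(u)\ge j\}$ for $j>a_k$. The other particles are absent.
\item The \emph{sink} has the input $N^0(u)=N(u,t)=a_k+\#\{j>a_k:X_j(t)<u\}$. It starts at $u=-\infty$ with all $N^i=a_k$.
\end{itemize}

Next fix $0<\kappa<1$. Examine $m\le\infty$ customers in turn, and let each one pass with probability $\kappa\tau^s$, where $s$ is the number of those who failed before. Let $J_m$ be the number who pass. A \emph{geometric step} with parameter $\kappa$ replaces every $N^i$, $i\ge1$, by $N^i+J_{N^{i-1}-N^i}$, simultaneously and independently. This is the geometric $q$-TASEP of \cite{BC2}.

Our solvable observable $\cN$ is defined as follows. Let $d=k-1$. Starting from $a=0$, apply $d$ geometric steps to obtain the initial values of the source. Note that $a_k$ is still zero. Run the Brownian particles until time $t>0$ and the sink until position $u$. Apply $d$ further geometric steps, and let $\cN$ be the final value of $N^k$. We also allow two simpler variants, in which the particles $j\ge1$ are packed at the origin and either $\cN=N(u,t)$ or $\cN=N^1(u)$ for a single sink queue. In all cases $k'$ denotes the total number of queues, and $\kappa_1,\dots,\kappa_{d'}$ are the parameters of all the steps.

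Set $\mathsf r(w)=\rho/(\rho-w)$ and
\begin{equation}\label{bracket}
\langle\phi\rangle=\tau^{n(n-1)/2}\int\prod_{j=1}^n\frac{\dd w_j}{2\pi\ii\,w_j}\prod_{i<j}\frac{w_i-w_j}{\tau w_i-w_j}\;\phi(w_1,\dots,w_n)\,.
\end{equation}
The contours are the upward lines $\Re w_j=c_j$, with $c_1<\rho$ and $0<c_{j+1}<\tau c_j$.

\begin{theorem}\label{moments}
One has $\E\,\tau^{n\cN}=\langle\prod_{j}\mathsf f(w_j)\rangle$, where
\[
\mathsf f(w)=e^{-(1-\tau)uw+\frac12(1-\tau)^2tw^2}\,\mathsf r(w)^{k'}\prod_{j=1}^{d'}(1-\kappa_jw/\rho)\,.
\]
\end{theorem}
A source with one queue and no sink gives \cite[Theorem 3.1]{SS} at coinciding points. The general scheme of proof is that of \cite{BCS,BC2}.\medskip

\begin{proof}
For $u_1\ge\dots\ge u_n$ and $0\le i_1\le\dots\le i_n\le k$ we compare
\[
\mathcal M(u,i)=\E\prod_j\tau^{N^{i_j}(u_j)}\qquad\text{with}\qquad U_\phi(u,i)=\Big\langle\prod_je^{-(1-\tau)u_jw_j}\phi(w_j)\mathsf r(w_j)^{i_j}\Big\rangle\,.
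\]
For the source we use closed clockwise contours instead of lines. Then $\mathcal C_1$ is a small circle around $\rho$, and $\mathcal C_{j+1}$ encloses $\mathcal C_j$ and $\tau\mathcal C_j$ but not $0$. For both kinds of contours,
\begin{equation}\label{exch}
\langle(w_{j+1}-\tau w_j)\,\Psi\rangle=0\quad\text{if $\Psi$ is symmetric in }w_j,w_{j+1}\,.
\end{equation}
Indeed, the prefactor cancels the pole at $w_{j+1}=\tau w_j$. The two contours can then be made equal, and the integrand is antisymmetric. A maximal set of indices with a common $u_j$ and a common $i_j\ge1$ is called a \emph{cluster}.\medskip

\noindent\textit{(i) geometric steps.} The function $s(m,c)=\E\,\tau^{cJ_m}$ satisfies $s(0,c)=1$ and
\[
s(m+1,c)=s(m,c)-\kappa(1-\tau^c)\tau^ms(m,c-1)\,.
\]
The solution is $\sum_l(-\kappa)^l\tau^{l(l-1)/2}(\tau^m;\tau^{-1})_l(\tau^c;\tau^{-1})_l/(\tau;\tau)_l$, which is symmetric in $m$ and $c$. So if all $u_j$ coincide, a step acts on $\mathcal M$ as follows. Independently in each cluster, of size $c$ say, the first $J_c$ levels $i_j$ are lowered by one.

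Multiplying $\phi$ by $1-\kappa w/\rho$ has the same effect on $U_\phi$. To see this, number a cluster $1,\dots,c$ and put $\Pi_l=\prod_{j\le l}\mathsf r(w_j)^{-1}$. For $l<c$, relation (\ref{exch}) allows us to replace $\Pi_lw_c$ by $\tau^{c-1-l}\Pi_lw_{l+1}$. Hence $\Pi_l(1-\kappa w_c/\rho)$ may be replaced by
\[
(1-\kappa\tau^{c-1-l})\Pi_l+\kappa\tau^{c-1-l}\Pi_{l+1}\,.
\]
By induction on $c$, the product $\prod_{j\le c}(1-\kappa w_j/\rho)$ may be replaced by $\E\,\Pi_{J_c}$.\medskip

\noindent\textit{(ii) queues.} Let $v$ be the largest $u_j$ with $i_j\ge1$, and move all these coordinates together. The jump rates give
\begin{equation}\label{ode}
\partial_v\mathcal M(u,i)=\sum_{S}\rho(1-\tau^{|S|})\big(\mathcal M(u,i-e_{\min S})-\mathcal M(u,i)\big)\,,
\end{equation}
where $S$ runs over the clusters at $v$ and $e_j$ is the $j$-th unit vector. The function $U_\phi$ satisfies the same equation. Indeed, by (\ref{exch}), $(1-\tau)\sum_{j\in S}w_j$ may be replaced by $(1-\tau^{|S|})w_{\min S}$, and $-w=\rho(\mathsf r(w)^{-1}-1)$.

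We argue by induction on $\sum_ji_j$ and, for a fixed sum, on the number of distinct $u_j$ with $i_j\ge1$. This reduces the identity $\mathcal M=U_\phi$ to two statements. It must hold for $i=0$. It must also hold when all $u_j$ with $i_j\ge1$ sit at the starting point of the tandem.\medskip

\noindent\textit{(iii) source.} If $i_1=0$ and $\phi$ is a polynomial, both sides vanish, since there is no pole inside $\mathcal C_1$. For $u=0$, $i_1\ge1$, and $\phi=1$ one has $U_\phi=1$, as is seen by expanding $\mathcal C_n,\dots,\mathcal C_1$ to infinity in turn. This agrees with $a=0$. By (i) and (ii), therefore, for $u_n\ge0$,
\begin{equation}\label{time0}
\E\prod_j\tau^{N(u_j,0)}=\Big\langle\prod_je^{-(1-\tau)u_jw_j}\phi_0(w_j)\Big\rangle\,,\qquad\phi_0(w)=\mathsf r(w)^k\prod_{j\le d}(1-\kappa_jw/\rho)\,.
\end{equation}

\noindent\textit{(iv) Brownian evolution.} Let $\phi_t(w)=\phi_0(w)e^{(1-\tau)^2tw^2/2}$ and $U_t(u)=U_{\phi_t}(u,0)$, with vertical contours. Then $U_t$ solves the heat equation. By (\ref{exch}) it satisfies the boundary condition of the mirror dynamics, the particles now being listed in decreasing order.

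To let $t\to0$, bend the contours to $c_j+\R_+e^{\pm\ii\varphi_j}$. Here $\pi/4<\varphi_1<\dots<\varphi_n<3\pi/4$, with $\varphi_j<\pi/2$ if $u_j>0$ and $\varphi_j>\pi/2$ otherwise. On these contours the double product in (\ref{bracket}) is bounded, and $\phi_0(w)/w=O(|w|^{-2})$. Hence $U_t$ extends continuously to $t=0$, and $|U_t(u)|\le Ce^{C|u|}$ for bounded $t$.

If $u_n\le0$, close the last contour to the left. The only pole is $w_n=0$, and its residue gives the same integral with $n-1$ variables. Once all remaining $u_j$ are positive, close the contours to the right, starting with the first. This yields (\ref{time0}). Thus $U_0(u)=\E\prod_j\tau^{N(u_j,0)}$ for all ordered $u$.

It\^o's formula now gives $U_t=P_tU_0$. The required integrability follows from Lemma \ref{comp}(ii). By (\ref{dual}), applied to the first $n'$ particles with $n'\to\infty$, we obtain $\E\prod_j\tau^{N(u_j,t)}=U_t(u)$. Packed data follow from the case $k=1$ by monotone convergence as $\rho\to\infty$.\medskip

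\noindent\textit{(v) sink.} We apply (ii) with $\phi=\phi_t$. The case $i=0$ is (iv). At the starting point $v=-\infty$ we argue as follows. By (\ref{ode}) and the induction hypothesis, $\Delta=\mathcal M-U_\phi$ satisfies $\partial_v\Delta=-\lambda\Delta$ with $\lambda\ge\rho(1-\tau)$. We may choose the contours with $\sum_jc_j<\rho$. Then $\Delta=o(e^{\rho(1-\tau)|v|})$ as $v\to-\infty$, which forces $\Delta=0$. Finally, (i) applied $d$ times gives the formula for $i_1=\dots=i_n=k$.
\end{proof}

\section{The Fredholm determinant and its asymptotics}\label{sec5}

We use the following standard consequence of unnesting the contours. Let $\mathsf f$ be analytic near the strip $0\le\Re w\le c_1$, with Gaussian decay in the strip. Then for small $|\zeta|$
\begin{equation}\label{fred}
\begin{gathered}
\sum_{n\ge0}\frac{(-\zeta)^n}{(\tau;\tau)_n}\Big\langle\prod_j\mathsf f(w_j)\Big\rangle=\det(1+K)\,,\\
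K(w,w')=\sum_{m\ge1}(-\zeta)^m\frac{\mathsf f(w)\mathsf f(\tau w)\cdots\mathsf f(\tau^{m-1}w)}{w'-\tau^mw}\,,
\end{gathered}
\end{equation}
where $K$ acts on $c_1+\ii\R$ with measure $\dd w/2\pi\ii$. This is \cite[Propositions 3.2.1 and 3.2.8]{BC1}, in the form for unbounded contours of \cite[Proposition 4.11]{BCF} and \cite[Proposition 4.1]{SS}. The contours are only translated within the strip, so no further property of $\mathsf f$ enters.

By Theorem \ref{moments} and the $\tau$-binomial theorem, the left side of (\ref{fred}) equals $\E[1/(-\zeta\tau^\cN;\tau)_\infty]$. We set $\mathsf e(m)=1/(-\tau^m;\tau)_\infty$. This function is increasing, and
\begin{equation}\label{ebound}
1-\tau^m/(1-\tau)\le\mathsf e(m)\le1/(1+\tau^m)\,.
\end{equation}

\begin{theorem}\label{asym}
Let $\gamma t=T$, $u=2T$, $\rho=1+M\ep$, and $\kappa_j=e^{-\ep\theta_j}$. Here $k',d'$ are fixed, $M$ lies in a compact subset of $[2,\infty)$, and the $\theta_j$ lie in a compact subset of $(0,\infty)$. Put $\eta=\ep(1+\beta+\beta^{-1}+\chi)$.\\
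(i) If $\eta$ is small enough, then $\P(\cN\le T-r/\ep)\le Ce^{-r}$ for all $r\ge0$.\\
(ii) If $\eta\to0$ and $M,\theta,r$ converge, then $\E\,\mathsf e(\cN-T+r/\ep)\to\mathcal F(r)$. The function $\mathcal F$ is continuous and does not depend on $\tau$. For $k'=0$ it equals $F_{\rm GUE}$, and $\chi$ may be omitted from $\eta$.\\
(iii) Under (\ref{H}), also $\P(\ep(T-\cN)\le r)\to\mathcal F(r)$.
\end{theorem}
\begin{proof}
One has $\mathsf f(w)=\mathsf g(w)/\mathsf g(\tau w)$ with
\[
\mathsf g(w)=e^{-2Tw+Tw^2/2}Q(w)\,,\qquad Q(w)=(w/\rho;\tau)_\infty^{-k'}\prod_j(\kappa_jw/\rho;\tau)_\infty\,.
\]
We work on the line $w=1+\ep+\ii\ep Y$. On the half-plane to its left, the first factors of the infinite products contribute $O(1/\ep)$ to $(\log Q)'$. All other factors together contribute $O(\chi)$. Thus on this half-plane
\begin{equation}\label{Qlip}
|Q(w)/Q(v)|\le e^{C|w-v|/\ep}\,.
\end{equation}

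\noindent\textit{Mellin-Barnes representation.} For each $w$ choose $b\in\{1,2\}$ such that $\sigma=(\log|w|+b\ep)/\beta$ satisfies $\beta\,{\rm dist}(\sigma,\Z)\ge\ep/2$, taking $b=1$ when possible. Let
\[
\mathsf h(v)=\frac{\mathsf g(w)}{\mathsf g(v)(w'-v)}\,.
\]
This function is analytic in the unit disc. For small $\zeta>0$ the residue theorem gives
\begin{equation}\label{MB}
K(w,w')=\sum_{1\le m<\sigma}(-\zeta)^m\mathsf h(\tau^mw)-\int_\R\frac{\dd\vartheta}{2\beta\sin\pi z}\,\zeta^z\,\mathsf h(v)\,,
\end{equation}
where $\log v=-b\ep+\ii\vartheta$ and $z=(\log w-\log v)/\beta$.

Take $\zeta=\tau^{-T+r/\ep}$. Whenever $v=\tau^zw$, one then has
\begin{equation}\label{phase}
\zeta^z\frac{\mathsf g(w)}{\mathsf g(v)}=e^{T(S(w)-S(v))}\Big(\frac wv\Big)^{-r/\ep}\frac{Q(w)}{Q(v)}\,,\qquad S(w)=\tfrac12w^2-2w+\log w\,.
\end{equation}
All estimates follow from the identity
\[
\Re S(w)-S(1)=(\Re w-1)^2-\Phi(|w|)\,,\qquad\Phi(x)=\tfrac12(x^2-1)-\log x\,.
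\]
Note that $\Phi'(1)=0$ and $\Phi''\ge1$. We assume that $r$ is bounded below. Then $|w/v|^{-r/\ep}$ obeys a bound of the form (\ref{Qlip}).\medskip

\noindent\textit{The integral.} Let $\|\vartheta\|={\rm dist}(\vartheta,2\pi\Z)$. For $x\ge1+\ep$ the derivative of $\Phi(x)$ with respect to $x^2$ is at least $\ep/2$. Moreover,
\[
(1-|v|\cos\vartheta)^2\ge(1-|v|)^2+c\ep\|\vartheta\|^2\,.
\]
Hence $T\,\Re(S(w)-S(v))\le C-cY^2-c\|\vartheta\|^2/\ep^2$. Since $|w-v|\le\ep(3+|Y|)+\|\vartheta\|$, this dominates (\ref{Qlip}).

Next, $|w'-v|\ge\ep$ and $\beta|\sin\pi z|\ge\ep$. For $|\vartheta|>\pi$ one also has $\beta|\sin\pi z|\ge\beta\sinh(\pi|\vartheta|/2\beta)\ge c\vartheta^2/\beta$. Therefore $\ep$ times the integral is bounded by $Ce^{-cY^2}$, and the part $|\vartheta|>\pi$ is bounded by $C\ep\beta e^{-cY^2}$.\medskip

\noindent\textit{The sum.} Here $v=\tau^mw$ and $|v|>e^{-2\ep}$. The distance $\delta=|w-v|=|w|-|v|$ is at least $(1-\tau)|w|$, which is much larger than $\ep|w|$. By convexity of $\Phi$,
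\[
\Re(S(w)-S(v))\le\ep^2+C\ep\delta-\delta^2/2\le-\delta^2/4\,.
\]
Together with (\ref{Qlip}) and $|w'-v|\ge\ep$, this bounds $\ep$ times each term by $e^{-T\delta^2/5}\le e^{-|w|^2/5\ep}$. There are at most $|w|/\ep$ terms. So $\ep$ times the sum is at most $e^{-1/(12\ep)}e^{-|Y|/6}$.\medskip

\noindent\textit{Conclusion.} For fixed $\ep$, the same estimates bound (\ref{MB}) by an integrable function of $w$, locally uniformly in $\zeta\in\mathbb C\setminus(-\infty,0]$. Indeed, $|\zeta|^\sigma$ is polynomially bounded in $|w|$, and $e^{|\arg\zeta||\Im z|}$ is absorbed by the sine. By Hadamard's bound and analytic continuation,
\[
\E\,\mathsf e(\cN-T+r/\ep)=\det(1+K)
\]
with $K$ given by (\ref{MB}).

In all terms $|w/v|\ge e^\ep$. For $r\ge0$ we therefore have $|\ep K|\le Ce^{-r-|Y|/6}$, and so $|1-\det(1+K)|\le Ce^{-r}$. By (\ref{ebound}) this proves (i).

For (ii) set $W=1+\ii Y$ and $V=-1+\ii\vartheta/\ep$. By dominated convergence the determinant converges to $\mathcal F(r)=\det(1+K_\infty)$ on $1+\ii\R$, where
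\[
K_\infty(W,W')=-\int_{-1+\ii\R}\frac{\dd V}{2\pi\ii}\,\frac{e^{W^3/3-V^3/3-r(W-V)}}{(W-V)(W'-V)}\Big(\frac{M-V}{M-W}\Big)^{k'}\prod_j\frac{M+\theta_j-W}{M+\theta_j-V}\,.
\]
The remaining factors of $Q(w)/Q(v)$ tend to $1$, because $\ep\chi\to0$. For $k'=0$ one has $Q=1$. Writing $(W-V)^{-1}e^{-r(W-V)}=\int_r^\infty e^{-x(W-V)}\dd x$ then turns $\det(1+K_\infty)$ into the Fredholm determinant of the Airy kernel on $(r,\infty)$.

Finally, (iii) follows from (ii), since $\mathsf e(\ell)\to1$, $\mathsf e(-\ell)\to0$, and $\ep\ell\to0$.
\end{proof}

\begin{cor}\label{wedge}
Assume (\ref{H}). If $x_\ep\to x$ and $y_\ep\to y$, then $\cL_\ep(x_\ep,0;y_\ep,1)$ converges in law to $\xi_{\rm GUE}-(x-y)^2$. Moreover, for some $c>0$, the random variables
\[
\sup_y\big(\cL_\ep(0,0;y,1)+c\,\varpi_\ep(y)\big)
\]
are tight from above.
\end{cor}
\begin{proof}
Pack the particles $j\ge1$ and let $\xi_j=X_j(1/\gamma)$. By scaling, $X(T/\gamma)$ has the law of $\sqrt T\xi$. Since $\{N(u,t)\ge n\}=\{X_n(t)<u\}$, Theorem \ref{asym}(iii) with $k'=0$ says that $n^{1/6}(\xi_n-2\sqrt n)$ converges in law to $\xi_{\rm GUE}$. This gives the first claim.

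Now apply Theorem \ref{asym}(i) with one sink queue and $M=2$, at any scale $T'\ge T/16$. Let $0\le r\le T'^{1/3}/2$ and $n=\lfloor T'-rT'^{1/3}\rfloor$. Removing the marks only speeds up the queue. Hence $\cN<n$ as soon as
\[
\sqrt{T'}\xi_j+E_j+\dots+E_n\ge2T'\quad\text{for some }j\le n\,,
\]
where the $E_i$ are independent exponential service times of rate $1+2T'^{-1/3}$.

Let $j$ lie in the window $[T'-T'^{2/3},T'-\frac12T'^{2/3}]$. Then $E_j+\dots+E_n\ge n-j-CT'^{1/3}$ with probability at least $\frac12$, and $T'+j\le2\sqrt{jT'}+T'^{1/3}$. Conditioning on $\xi$, we obtain
\[
\P\big(\xi_j\ge2\sqrt j+(r+C)T'^{-1/6}\text{ for some $j$ in the window}\big)\le Ce^{-r}\,.
\]
Take $T'=T+iT^{2/3}/32$ with $i\in\Z$, and $r=r_0+2\log(1+|i|)$. These windows cover all $j\ge T/16$. So with probability at least $1-Ce^{-r_0}$,
\[
\sqrt T\xi_j-j-T\le-(\sqrt j-\sqrt T)^2+C\big(r_0+\log(2+|j-T|T^{-2/3})\big)T^{1/3}
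\]
for all such $j$. For $j=n(y,1)$ one has $(\sqrt j-\sqrt T)^2\ge c\,\varpi_\ep(y)/\ep-1$. For $j<T/16$, the ordering of the particles gives $\sqrt T\xi_j-j-T\le-T/3$, which suffices.
\end{proof}

We can now prove the last assertion of Theorem \ref{main}. In that regime $\ep/\beta\to0$, so Theorem \ref{asym}(ii) applies with $k'=0$. If $\ep m\to c'>0$, then $\tau^m/(1-\tau)=\ep^{c'/c-1+o(1)}$. By (\ref{ebound}) and the bound $\mathsf e(m)\le\exp(-\tau^m/(2-2\tau))$, valid for $m\ge0$, we see that $\mathsf e(m)\to0$ for $c'<c$ and $\mathsf e(m)\to1$ for $c'>c$. Hence $\ep(T-\cN)\to\xi_{\rm GUE}-c$ in law. The scaling argument above transfers this to $\cL_\ep(0,0;0,1)$.

\section{From random to arbitrary boundary data}\label{sec6}

We assume (\ref{H}) from now on. Fix integers $y_*\ge3$, $M\ge y_*+3$, and $k\ge 2$. Set $\rho=1+M\ep$, $t=T/\gamma$, $n_*=n(y_*,1)$, and $u_*=n_*+T$. Let $A,A'\in\R^k$ have nondecreasing coordinates. Start the source from $a_{k+1-\nu}=\lfloor A_\nu/\ep\rfloor$, and read off from the sink
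\[
Y_\ep(A,A')=\ep\min_{1\le\nu\le k}\big(N^\nu(u_*)+\lfloor A'_\nu/\ep\rfloor-n_*\big)\,.
\]
A star on $\E$ or $\P$ refers to the model with $\tau=\ep^{20}$, which satisfies (\ref{H}).

\begin{pro}\label{indep}
For all $A,A'$, and every nondecreasing Lipschitz function $\psi$ which is constant on each side of a compact interval,
\[
\E\,\psi(Y_\ep(A,A'))-\E^*\psi(Y_\ep(A,A'))\to0\,.
\]
\end{pro}

The proof rests on the fact that the geometric steps generate enough boundary laws. Start from $a_0=\infty$ and $a_i=0$ for $i\ge1$. In step $s$, replace $a_i$ by $\min(a_i+E_i,a_{i-1})$, simultaneously for all $i\ge1$, with independent exponential variables $E_i$ of rate $\theta_s$. Let $\mu_\theta$ be the law of $(a_1,\dots,a_d)$ after $d$ steps. It is carried by $\mathbb W_d=\{a_1>\dots>a_d>0\}$. The next lemma is a relative of the Dieker-Warren inversion \cite{DW} used in \cite{V}.

\begin{lemma}\label{total}
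Let $\phi$ be bounded and measurable on $\mathbb W_d$. If $\int\phi\,\dd\mu_\theta=0$ for all $\theta\in(0,\infty)^d$, then $\phi=0$ almost everywhere.
\end{lemma}
\begin{proof}
Let $x_1\ge\dots\ge x_d\ge0$, let the $\theta_j$ be distinct, and put $C_{ij}=\theta_j^{i-1}e^{-\theta_jx_i}$. We claim that
\begin{equation}\label{surv}
\mu_\theta(a_i>x_i\text{ for all }i)=\det[C_{ij}]_{i,j=1}^d\Big/\prod_{i<j}(\theta_j-\theta_i)\,.
\end{equation}
The event occurs if and only if, in the last step, $E_d>x_d$ and the previous values satisfy $a_i>\max(x_i-E_i,x_{i+1})$ for $i<d$. Use (\ref{surv}) for $d-1$ and average row by row. One computes
\[
\E\,\theta_j^{i-1}e^{-\theta_j\max(x_i-E_i,\,x_{i+1})}=\frac{\theta_d}{\theta_d-\theta_j}\Big(C_{ij}-\frac{C_{id}}{C_{i+1,d}}\,C_{i+1,j}\Big)\,.
\]
The bracket is the row reduction which clears the last column of $[C_{ij}]$. Since $C_{dd}=\theta_d^{d-1}e^{-\theta_dx_d}$, this proves (\ref{surv}).

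Differentiating (\ref{surv}), we see that the hypothesis reads
\begin{equation}\label{lap}
\int_{\mathbb W_d}\phi(a)\det[\theta_j^{i-d}e^{-\theta_ja_i}]_{i,j=1}^d\,\dd a=0\,.
\end{equation}
Extend $\phi$ by zero, and let $\Xi$ be obtained by integrating it $d-i$ times from $0$ in the $i$-th variable, for each $i$. By uniqueness of the Laplace transform, (\ref{lap}) says that the antisymmetrization of $\Xi$ vanishes. But $\Xi(\lambda)=0$ unless $\lambda_d$ is the smallest coordinate. Hence the antisymmetrization in the first $d-1$ variables alone vanishes. Transforming back, we find that $\phi(\cdot,\lambda_d)$ satisfies (\ref{lap}) with $d-1$ in place of $d$, for almost every $\lambda_d$. The lemma follows by induction.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{indep}}: Let $\phi_\ep(A,A')=\E\,\psi(Y_\ep(A,A'))$. The source, the Brownian evolution, and the sink are all monotone. Adding $1$ to every $a_i$ shifts the labels, and so adds $\ep$ to $Y_\ep$ in law. Hence $\phi_\ep$ is Lipschitz, uniformly in $\ep$, up to a rounding error $O(\ep)$. By translating $\psi$ we may assume $A_1=A'_1=0$.

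Consider a geometric step with $\kappa=e^{-\ep\theta}$. Let $\mathsf E$ be the number of customers who pass before the first failure in an infinite line. Then $\ep\mathsf E$ converges in law to an exponential variable of rate $\theta$. The number who pass after the first failure has mean at most $\chi$. So, up to errors of mean $O(\chi)=o(1/\ep)$, the step is
\[
N^i\to\min(N^i+\mathsf E_i,N^{i-1})\,.
\]
This map is a contraction in the supremum norm, so the errors of successive steps merely add.

For the source it follows that $\ep(a_1,\dots,a_d)\to\mu_\theta$ in law. For the sink, $d$ such steps turn $N^k$ into $\min_\nu(N^\nu+b_\nu)$. Here $b_\nu$ is the least cost of a $d$-step path from level $\nu$ to level $k$, where moving up is free and staying at level $i$ costs $\mathsf E_i$. In the same terms, $a_i$ is the least cost from level $1$ to level $i$. Reversing the paths shows that $b_1=0$ and $\ep(b_k,\dots,b_2)\to\mu_{\theta'}$ in law, where $\theta'$ lists the sink parameters in reverse order. Therefore, with $u=u_*$,
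\begin{equation}\label{avg}
\E\,\psi(\ep(\cN-n_*))=\iint\phi_\ep\,\dd\mu_\theta\,\dd\mu_{\theta'}+o(1)\,.
\end{equation}

Now rescale space by the factor $u_*/2T=1+\ep y_*+O(\ep^3)$. This puts us in the setting of Theorem \ref{asym}, with $T$ replaced by $u_*^2/4T=n_*+(y_*^2+o(1))/\ep$ and $M$ by $M-y_*+o(1)$. Hence the left side of (\ref{avg}) has a limit which does not depend on $\tau$.

By the Arzel\`a-Ascoli theorem, $\phi_\ep-\phi^*_\ep$ converges locally uniformly along subsequences. Every limit is bounded, continuous, and has integral zero against all $\mu_\theta\otimes\mu_{\theta'}$. Applying Lemma \ref{total} in each group of variables shows that it vanishes.\hspace*{\fill}$\Box$

\section{The KPZ fixed point and the directed landscape}\label{sec7}

Let $h_\ep$ be started from $X[f]$, and define
\[
R_\ep(f,g)=\sup_y\big(h_\ep(y,1)+g(y)\big)\,,\qquad R(f,g)=\sup_{x,y}\big(f(x)+\cL(x,0;y,1)+g(y)\big)\,.
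\]
The support of a function is the set where it is finite.

We first describe the tandems with the marks removed. Let $\mathsf G[(m,i)\to(n,i')]$ be the last passage time through independent exponential weights of rate $\rho$. The first index is the customer and the second is the queue. The source then has the profile
\[
F_\ep(x)=\ep\max_\nu\big(\mathsf G[(\lfloor A_\nu/\ep\rfloor+1,k+1-\nu)\to(n,k)]-n\big)\,,\qquad n=n(x,0)\,.
\]
The event $Y_\ep\ge0$ becomes $\sup_y(h_\ep(y,1)+G_\ep(y))<0$, where
\[
G_\ep(y)=\ep\max_\nu\big(\mathsf G'[(n,1)\to(n_*-\lfloor A'_\nu/\ep\rfloor,\nu)]-n_*+n\big)\,,\qquad n=n(y,1)\,,
\]
and $\mathsf G'$ is an independent copy of $\mathsf G$. Up to rounding, $G_\ep(y_*-\cdot)$ has the law of $F_\ep$ with $A'$ in place of $A$.

For a Lipschitz function $\phi$ on $\R$ and large $M$ we choose
\begin{equation}\label{choice}
k=2M^2y_*\,,\qquad x_\nu=\max(1,\nu/2M^2)\,,\qquad A_\nu(\phi)=2Mx_\nu-\phi(x_\nu)\,.
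\end{equation}
These $A_\nu$ are positive and nondecreasing. The following lemma adapts a construction of \cite{V}. It is proved in Appendix \ref{appA}.

\begin{lemma}\label{approx}
With $A=A(\phi)$, and for every $\delta>0$,
\[
\lim_{M\to\infty}\liminf_{\ep\to0}\P\big(F_\ep\ge\phi-\delta\text{ on }[1,y_*]\,,\ F_\ep\le\phi+\delta\text{ on }\R\big)=1\,.
\]
\end{lemma}

Let $f,g$ be upper semicontinuous, with nonempty supports contained in a compact subset of $(1,y_*-1)$. Put $f^\delta(x)=\delta+\sup_{x'}(f(x')-|x-x'|/\delta)$ and
\[
\mathcal E(f,g)=\big\{Y_\ep\big(A(f^\delta),A(g^\delta(y_*-\cdot))\big)\ge0\big\}\,.
\]
Since $Y_\ep$ is a minimum over $\nu$, we have the exact identity
\begin{equation}\label{maxlin}
\mathcal E(f,\max_ig_i)=\bigcap_i\mathcal E(f,g_i)\,.
\end{equation}
In the next proposition the limits are taken in the order $\ep\to0$, $M\to\infty$, $\delta\to0$.

\begin{pro}\label{inner}
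(i) If $\P(R(f,g)=0)=0$, then $\P(\mathcal E(f,g))\to\P(R(f,g)\le0)$.\\
(ii) Let $f_\ep,g_\ep$ be supported in a fixed compact subset of $(1,y_*-1)$ and satisfy (\ref{usc}) with limits $f,g$. Then $\P\big(\mathcal E(f,g),\ R_\ep(f_\ep,g_\ep)>0\big)\to0$.
\end{pro}
\begin{proof}
(ii) For small $\ep$ one has $f_\ep\le f^\delta-\delta/2$ and $g_\ep\le g^\delta-\delta/2$. By Lemma \ref{approx}, $F_\ep\ge f_\ep$ and $G_\ep\ge g_\ep$ with probability tending to one. The marks slow down both tandems. In the source this moves the particles to the right, and in the sink it lowers $Y_\ep$. So, outside an event of vanishing probability, $\mathcal E(f,g)$ implies $R_\ep(f_\ep,g_\ep)\le0$.

(i) By Proposition \ref{indep} we may pass to $\tau=\ep^{20}$, at the price of changing $g^\delta$ by $\pm\delta/4$. Only labels up to $n_*\le2T$ matter. With probability $1-O(kT\ep^{20})$, each of these customers meets a zero mark at the first ring which could serve it, in every queue. By Lemma \ref{comp}(ii) and (iii), the corresponding particles differ from those for $p=0$ by $O(\ep^{20}T^{5/2})$ in mean. So, up to $o(1)$ in the threshold, the event in question is
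\begin{equation}\label{ref}
\sup_{x\ge0,\,y\le y_*}\big(F_\ep(x)+\cL^0_\ep(x,0;y,1)+G_\ep(y)\big)<0\,.
\end{equation}

We abbreviate $\cL^0_\ep(x,y)=\cL^0_\ep(x,0;y,1)$. Since last passage paths cross, for $x\ge0$ and $y\le y_*$,
\[
\cL^0_\ep(x,y)\le\cL^0_\ep(0,y)+\cL^0_\ep(x,y_*)-\cL^0_\ep(0,y_*)\,.
\]
The supremum of the first term is tight, by Corollary \ref{wedge} with $\tau=\ep^{20}$ and the coupling just used. The same holds for the second term by reversing the paths. Thus $\cL^0_\ep$ is bounded above on the whole quadrant by a tight random variable.

By Lemma \ref{approx}, with probability tending to one the supremum in (\ref{ref}) lies between
\[
\sup(f+\cL_\ep^0+g)\qquad\text{and}\qquad\delta+\sup_{x\ge0,\,y\le y_*}(f^\delta+\cL^0_\ep+g^\delta)\,.
\]
Since $f^\delta$ and $g^\delta$ decay linearly, both bounds converge in law to the same expressions with $\cL$. As $\delta\to0$, the second one decreases to $R(f,g)$.
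\end{proof}

Shifting labels and positions by the same integer translates $x$ and $y$, so the location of the supports is immaterial. Adding constants to $g$, we conclude that
\begin{equation}\label{upper}
\limsup_{\ep\to0}\P(R_\ep(f_\ep,g_\ep)>r)\le\P(R(f,g)\ge r)\qquad\text{for all }r\,,
\end{equation}
whenever the supports stay in a compact set and (\ref{usc}) holds.

Next we put Proposition \ref{rev} in scaled form. Let $f_\ep$ be admissible, and let $g_\ep\to g$ have a bounded number of support points in a compact set. Let $X=X[f_\ep]$. Let $X'$ be the least configuration with $X'_{-n}\ge-n+g_\ep(y)/\ep$ for $n=n(y,1)$. Then
\[
R_\ep(f_\ep,g_\ep)=\ep\sup_j\big(X_j(T/\gamma)+X'_{-j}\big)-\ep T\,.
\]
Apply Proposition \ref{rev}, and shift the labels and positions of $X'$ by $\lfloor T\rfloor$. This gives, uniformly in $r$,
\begin{equation}\label{revscaled}
\P(R_\ep(f_\ep,g_\ep)\le r)\ge\P(R_\ep(\tilde g_\ep,\tilde f_\ep)<r)-o(1)\,.
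\end{equation}
Here $\tilde g_\ep$ is $g_\ep(-\cdot)$, up to rounding of the argument. The graph of $\tilde f_\ep$ is the reflected graph of $f_\ep$, with the point above $x$ moved by $O(\ep^2\ell+\ep^4|x|)$ horizontally and by $O(\ep\ell+\ep^3|x|)$ vertically. Hence $\tilde f_\ep$ is admissible with limit $f(-\cdot)$. For bounded supports the operation is just a reflection and a shift by $\ell$ labels, and it can be inverted. Recall also that $R(f,g)$ and $R(g(-\cdot),f(-\cdot))$ have the same law, by reversal of last passage paths.

\begin{theorem}\label{finite}
Let $f,g$ have finite nonempty supports. Let $f_\ep\to f$ and $g_\ep\to g$, with supports in a fixed compact set. Then $R_\ep(f_\ep,g_\ep)\to R(f,g)$ in law.
\end{theorem}
\begin{proof}
Call $(f,g)$ \emph{good} if the assertion holds for all such sequences. In view of (\ref{upper}), only a lower bound on $R_\ep$ is needed. By monotonicity we may therefore assume that $f_\ep$ and $g_\ep$ have one support point for each support point of $f$ and $g$.

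\textit{(a)} If both supports are single points, the pair is good by Corollary \ref{wedge}.

\textit{(b)} Write $g=\max_ig_i$ and $g_\ep=\max_ig_{i,\ep}$, with one-point supports. We claim that $(f,g)$ is good if all $(f,g_i)$ are. After adding a constant to $g$, chosen outside a countable set, none of the limit laws has an atom at $0$.

By Proposition \ref{inner}, the event $\mathcal E(f,g_i)$ is asymptotically contained in $\{R_\ep(f_\ep,g_{i,\ep})\le0\}$. Since $(f,g_i)$ is good, the two events also have the same limiting probability. So their symmetric difference has vanishing probability. Intersecting over $i$ and using (\ref{maxlin}), we find
\[
\lim\P(R_\ep(f_\ep,g_\ep)\le0)=\lim\P(\mathcal E(f,g))=\P(R(f,g)\le0)\,.
\]

\textit{(c)} If $(f,g)$ is good, then (\ref{revscaled}) supplies the lower bound for $(g(-\cdot),f(-\cdot))$. So this pair is good as well.

By (a) and (b), every pair in which $f$ has a single support point is good. By (c), so is every pair in which $g$ has a single support point. A second application of (b) completes the proof.
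\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}(i)}: We use the following result \cite[Theorem 1.3 and Remark 1.4]{DZ}. Let NW be the set of functions with finite support in $\mathbb Q$ and rational values there. For rational $s\le t$, let $\mathcal K_{s,t}$ be random maps from NW to upper semicontinuous functions of subparabolic growth. Suppose that
\begin{itemize}
\item $\mathcal K_{s,t}f$ has the law of $\fh(\cdot,t-s)$ started from $f$;
\item the maps belonging to disjoint time intervals are independent;
\item $g\le\mathcal K_{s,r}f$ implies $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$, for $s\le r<t$;
\item $\mathcal K_{s,t}(f+c)=\mathcal K_{s,t}f+c$ for rational $c$.
\end{itemize}
Then $\mathcal K_{s,t}f(y)=\max_x(f(x)+\cL(x,s;y,t))$ for a directed landscape $\cL$. One may replace $\mathbb Q$ by another countable dense set.

Let $\mathcal K^\ep_{s,t}f$ be the rescaled height at time $t$ of the system started from $f$ at time $s$. Apply Theorem \ref{finite} with $\ep(t-s)^{-1/3}$ in place of $\ep$. It shows that $\mathcal K^\ep_{s,t}f$ converges to the KPZ fixed point in finite-dimensional distributions. Take a joint subsequential limit over all rational arguments and extend it continuously in $y$. Set $\mathcal K_{s,s}f=f$.

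The first property has just been shown. The second and fourth hold before the limit. For the third, realize the convergence almost surely and let $g\le\mathcal K_{s,r}f$. Since $g$ has finite support, $g-\delta\le\mathcal K^\ep_{s,r}f$ for small $\ep$. Lemma \ref{comp}(i) then gives $\mathcal K^\ep_{r,t}g-\delta\le\mathcal K^\ep_{s,t}f$, and we let $\ep\to0$ and $\delta\to0$.

Taking $f$ with one support point identifies the limit of $\cL_\ep$. Any finite set of real arguments is covered by enlarging $\mathbb Q$ to a countable field.\hspace*{\fill}$\Box$\medskip

\noindent\textbf{Proof of Theorem \ref{main}(ii)}: By scaling it suffices to consider a point $(y,1)$ when comparing laws. Apply (\ref{revscaled}) with $g_\ep$ supported at $y$. By Corollary \ref{wedge} and (\ref{growth}), the part of the supremum $R_\ep(\tilde g_\ep,\tilde f_\ep)$ outside $[-x_*,x_*]$ tends to $-\infty$ in probability, as $\ep\to0$ and then $x_*\to\infty$. The part inside is controlled by (\ref{upper}). Hence every limit point of $h_\ep(y,t)$ is stochastically smaller than $\fh(y,t)$.

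Conversely, choose $x_\ep\to x$ with $f_\ep(x_\ep)\to f(x)$. By (\ref{restart}),
\[
h_\ep(y,t)\ge f_\ep(x_\ep)+\cL_\ep(x_\ep,0;y,t)\,.
\]
Both $\cL_\ep(x_\ep,0;y,t)$ and $\cL_\ep(x,0;y,t)$ lie below the height started from the function which is zero on $\{x,x_\ep\}$ and $-\infty$ elsewhere. By Theorem \ref{finite} all three variables have the same limit law. So their differences tend to zero in probability.

Let $x$ run through a countable set over which the graph of $f$ is dense. We conclude that, in any joint subsequential limit with $\cL_\ep$, the limit of $h_\ep(y,t)$ is at least $\fh(y,t)$ almost surely. Being also stochastically smaller, it equals $\fh(y,t)$. This identifies the limit as a function of $\cL$, simultaneously for all points and initial data under consideration.\hspace*{\fill}$\Box$

\section{A lower tail bound, uniform convergence}\label{sec8}

Let $\lambda_n$ be the largest eigenvalue of the $n\times n$ GUE with weight $e^{-x^2/2}$. By \cite[Theorem 1]{LR},
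\begin{equation}\label{LR}
\P\big(|\lambda_n-2\sqrt n|\ge rn^{-1/6}\big)\le Ce^{-cr}\,,\qquad0\le r\le n^{2/3}\,.
\end{equation}

\begin{lemma}\label{lower}
Pack the particles $j\ge1$ at the origin. For small $\ep$ and all $n\ge1$, $t>0$, $u\in\R$,
\[
\P\big(X_{n+2\ell}(t)<u\big)\le2\,\P\big(\sqrt{\gamma t}\,\lambda_n\le u\big)+2\ep^{30}\,.
\]
\end{lemma}
\begin{proof}
In (\ref{fred}) take $k'=0$ and write $(w'-\tau^mw)^{-1}=\int_u^\infty e^{-(x-u)(w'-\tau^mw)}\dd x$. Exchange the two factors in the determinant and carry out the Gaussian $w$-integral. The result is the kernel
\[
\sum_{m\ge1}(-\zeta)^m\,p_{(1-\tau^{2m})\gamma t}(x-\tau^mx')
\]
on $(u,\infty)$, where $p_s$ is the Gaussian density of variance $s$. By Mehler's formula, the $m$-th Gaussian is conjugate to $\sum_j\tau^{mj}\psi_j(x)\psi_j(x')$. Here the $\psi_j$ are the Hermite functions for the weight $e^{-x^2/2\gamma t}$. Summing over $m$ and continuing analytically in $\zeta$, we obtain
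\[
\E\,\mathsf e(N(u,t)-\nu)=\det(1-K_\nu)_{L^2(u,\infty)}\,,\qquad K_\nu=\sum_{j\ge0}\frac{\psi_j\otimes\psi_j}{1+\tau^{\nu-j}}\,.
\]
This is the kernel of \cite{MNS}. The identity is a form of the discrete Hermite formula of \cite{BO}.

Take $\nu=n+\ell$. Then $1\ge K_\nu\ge(1-\tau^\ell)\sum_{j<n}\psi_j\otimes\psi_j$, and the last sum is the GUE kernel. So the determinant is at most $\E\,\tau^{\ell\,\#}$, where $\#$ is the number of rescaled eigenvalues above $u$. This in turn is at most $\P(\sqrt{\gamma t}\lambda_n\le u)+\tau^\ell$. By (\ref{ebound}), the left side is at least $\frac12\P(N(u,t)\ge n+2\ell)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}(iii)}: We use a chaining argument, as is done for last passage models in \cite{DV}. By (\ref{restart}), for time ordered points,
\begin{equation}\label{tri}
\cL_\ep(P;P'')\ge\cL_\ep(P;P')+\cL_\ep(P';P'')\,,\qquad h_\ep(P')\ge h_\ep(P)+\cL_\ep(P;P')\,.
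\end{equation}
Let $\mathcal G_i=4^{-i}\Z\times8^{-i}\Z$, and let $I$ be maximal with $8^{-I}\ge\ep$. For $P=(x,s)$ choose $\pi_iP\in\mathcal G_i$ with time in $[s+8^{-i},s+2\cdot8^{-i})$ and position within $4^{-i}$ of $x$. Lemma \ref{lower} and (\ref{LR}) give, for $i\le I$ and $1\le r\le1/\ep$,
\begin{equation}\label{link}
\P\big(\cL_\ep(P;\pi_iP)<-r2^{-i}-C\ep\ell\big)\le Ce^{-cr}+2\ep^{30}\,.
\end{equation}

Fix a compact set and an integer $i_0$. Move a point $P$ of this set first to the next integer microscopic time, keeping its label. Then apply $\pi_I,\pi_{I-1},\dots,\pi_{i_0}$ in turn, and call the result $P^+$.

Consider the first link, with label $m$. By Lemma \ref{comp}(ii), its passage time is bounded below by $-C\sum_{i\ge m}\tau^{i-m}{\rm osc}(B_i)$, the oscillation being taken over a unit time interval. With probability tending to one, all the relevant oscillations are at most $C\sqrt{\log(\ep^{-1}+|i|)}$. So the first link loses $O(\ep\sqrt{\log(1/\ep)}/(1-\tau))=o(1)$ in $\cL_\ep$, uniformly in $P$.

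There are $O(\ep^{-6})$ possible links at level $I$, and $O(32^i)$ at level $i<I$. Take $r=C'i$ in (\ref{link}), with $C'$ large. A union bound shows that, with probability tending to one as $\ep\to0$ and then $i_0\to\infty$,
\[
\inf_P\cL_\ep(P;P^+)\ge-C'\sum_{i\ge i_0}i2^{-i}-C\ep\ell\log(1/\ep)-o(1)\,.
\]
The middle term vanishes, because $\beta\gg\ep\log^2(1/\ep)$. Chaining backwards in time in the same way gives points $P^-\in\mathcal G_{i_0}$ with the same lower bound for $\cL_\ep(P^-;P)$. Both $P^\pm$ lie within $O(4^{-i_0})$ of $P$.

Given $\delta>0$, choose $i_0$ large. By (\ref{tri}), with high probability and uniformly on the compact set,
\[
\begin{gathered}
\cL_\ep(P^+;Q^-)-\delta\le\cL_\ep(P;Q)\le\cL_\ep(P^-;Q^+)+\delta\,,\\
h_\ep(Q^-)-\delta\le h_\ep(Q)\le h_\ep(Q^+)+\delta\,.
\end{gathered}
\]
These bounds involve only finitely many grid points. Parts (i) and (ii), together with the continuity of $\cL$ and $\fh$, complete the proof.\hspace*{\fill}$\Box$

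\appendix
\section{Appendix: Proof of Lemma \ref{approx}}\label{appA}

Indices $\nu<2M^2$ have the same $A_\nu$ as $\nu=2M^2$ and use fewer queues. They can therefore be discarded from the maximum. Also $F_\ep=-\infty$ on $x<0$.

Let $W_\nu(x)$ be the last passage time on $[0,x]$ through the top $\nu$ of $k$ standard Brownian motions. It has the law of $\sqrt x\,\lambda_\nu$ \cite{Bar,GTW}. For fixed $M$, Donsker's theorem shows that $F_\ep$ converges in law to
\[
F(x)=\max_\nu\big(-A_\nu+\sqrt2\,W_\nu(x)-2Mx\big)\,.
\]
The convergence is uniform on compact subsets of $(0,\infty)$, and the corresponding upper bound holds uniformly up to $x=0$.

We claim that, with probability tending to one as $M\to\infty$,
\begin{equation}\label{shape}
|W_\nu(x)-2\sqrt{\nu x}|\le M^{-1/6}(1+\sqrt x)\qquad\text{for }2M^2\le\nu\le k,\ \ 0\le x\le M^{10}\,.
\end{equation}
On a grid of mesh $M^{-4}$ this follows, with half the error, from (\ref{LR}) and a union bound. Between grid points, $W_\nu$ minus the top Brownian motion is nondecreasing. Over one mesh interval, both that Brownian motion and $2\sqrt{\nu x}$ vary by $O(1/M)$, with high probability. This proves (\ref{shape}).

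By the choice (\ref{choice}),
\[
-A_\nu+2\sqrt{2\nu x}-2Mx=\phi(x_\nu)-2M(\sqrt x-\sqrt{x_\nu})^2\,.
\]
The points $x_\nu$ fill $[1,y_*]$ with mesh $1/2M^2$, which gives $F\ge\phi-\delta/2$ there. With $\Delta=|x-x_\nu|$ one has $(\sqrt x-\sqrt{x_\nu})^2\ge c\min(\Delta,\Delta^2)$. Since $\phi$ is Lipschitz, this gives $F\le\phi+\delta/2$ on $[0,M^{10}]$ for large $M$.

It remains to treat $x\ge M^{10}$. Let $S_i$ be the centered partial sums of the weights of queue $i$. For small $\ep$,
\[
F_\ep(x)\le1-Mx+2\ep\sum_{i\le k}\max_{n\le n(x,0)}|S_i(n)|\,.
\]
Apply Doob's inequality on dyadic intervals. It shows that the last term is at most $x$ for all $x\ge M^{10}$, except with probability $O(k^2M^{-10})=O(M^{-6})$. Then $F_\ep(x)\le1-(M-1)x\le\phi(x)$.\hspace*{\fill}$\Box$

\section{Appendix: Wedge, flat, and stationary data}\label{appB}

\begin{cor}\label{classical}
Fix $0<p<q$ and $b>0$. Let $X_0(0)=0$ and $n=\lfloor\gamma t/b^2\rfloor$. As $t\to\infty$, the probability
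\[
\P\big(X_n(t)\le2\gamma t/b+(b\gamma t)^{1/3}r\big)
\]
converges to\\
(i) $F_{\rm GUE}(r)$, if the gaps are independent and exponential, with mean $b_-\in(b,\infty]$ on the left and mean $b_+\in[0,b)$ on the right;\\
(ii) $F_{\rm GOE}(2^{2/3}r)$, if $X_j(0)=bj$;\\
(iii) the Baik-Rains distribution function $F_{\rm BR}(r)$, if all gaps are independent and exponential with mean $b$.\\
Moreover, (\ref{SSlimit}) holds.
\end{cor}
\begin{proof}
Rescale space by $1/b$ and set $\ep^{-3}=\gamma t/b^2$. In the three cases the initial profile $f_\ep$ converges in law to the narrow wedge, to zero, and to a two-sided Brownian motion of variance $2$. In each case $\sup_x(f_\ep(x)-|x|)$ is tight. After a Skorokhod representation along subsequences, $f_\ep$ is therefore almost surely admissible, and Theorem \ref{main} applies conditionally on the initial data. The three laws of $\fh(0,1)$ are the stated ones, see \cite[Section 4]{MQR}.

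For (\ref{SSlimit}) take $b=2/a$, $b_+=1$, $b_-=\infty$, so that $T=a^2t/4$. Up to rounding, the event in (\ref{SSlimit}) is $\{h_\ep(y_\ep,1)\le r\}$ with $y_\ep\to0$. The claim follows from Theorem \ref{main}(iii).
\end{proof}

These are Conjectures A.1 to A.3 of \cite{SS} for the pressure $P(b)=1/b$ of point interactions. To match them, the coefficient $A$ there has to be read as the gap variance $-1/P'(b)=b^2$, as Brownian scaling requires. The sign of the fluctuation term has to be taken as in \cite[Eq.~(1.14)]{SS} for the totally asymmetric flat case.

\end{document}
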